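\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thm:group}}
\newtheorem*{thmB}{Theorem~\ref{thm:manifold}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Analytic response of the spectral radius on hyperbolic groups and of the bottom of the spectrum in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

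\begin{document}
\maketitle

\begin{abstract}
A perturbation theory is developed for a spectral edge which is not an eigenvalue, for operators commuting with a cocompact action of a hyperbolic group. It is shown that the spectral radius of a symmetric, finitely supported random walk on a non-elementary hyperbolic group is a real-analytic function of the step distribution. It is also shown that the bottom of the spectrum of the Laplacian on the universal cover of a closed negatively curved manifold is a real-analytic function of the metric. In both cases the first variation is expressed through the unperturbed Green function. The main step is to solve a Poisson equation at the edge itself, for H\"older data of mean zero and without loss of regularity. The edge then appears as the turning point of an analytic family of positive solutions.
\end{abstract}

\section{Introduction}

This paper concerns the dependence of two classical invariants on the data that define them. The first is the \emph{spectral radius}
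\[
\rho(\mu)=\limsup_{n\to\infty}\mu^{*n}(e)^{1/n}
\]
of a probability measure $\mu$ on a group $\Gamma$ \cite{Kes}. The second is the \emph{bottom of the spectrum} $\lambda_0(g)$ of $-\Delta_g$ on the universal cover of a closed Riemannian manifold $(M,g)$. They give the exponential decay rates of the return probabilities and of the heat kernel. Together with the drift and the entropy, they are the basic asymptotic characteristics of a random walk or of Brownian motion.

The regularity of the drift and the entropy has been studied in detail. On hyperbolic groups they are Lipschitz in $\mu$ by Ledrappier \cite{Led}, differentiable by Mathieu \cite{Mat}, and analytic by Gou\"ezel \cite{G17}. In negative curvature, Katok, Knieper, Pollicott and Weiss \cite{KKPW} proved that the topological entropy varies smoothly with the metric. Ledrappier and Shu \cite{LS} showed that along a $C^k$ curve of metrics the drift of Brownian motion is $C^{k-2}$ and its entropy is $C^1$.

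Much less is available for $\rho$ and $\lambda_0$. On symmetric measures $\rho$ is an operator norm, hence convex, and $\lambda_0$ is locally Lipschitz by its variational characterisation. On free groups $\rho$ can be studied through the finite algebraic system satisfied by the Green function \cite{Lal}. To our knowledge, not even differentiability has been established for general hyperbolic groups, surface groups included, or for metrics of variable negative curvature. We prove that both functions are real-analytic.

The obstacle is that the edge of the spectrum is not an isolated eigenvalue, so that the perturbation theory of \cite{Kato} does not apply. The Green function at the edge is finite but not square integrable, and its perturbation series diverges already at first order. The results on drift and entropy do not meet this difficulty, since they involve the Green function only at a point outside the spectrum.

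The closest earlier works are those of Gou\"ezel and Lalley \cite{GL}, Gou\"ezel \cite{G14}, and Ledrappier and Lim \cite{LL}. For a \emph{fixed} walk or metric, they extend Ancona's inequalities \cite{Anc} up to the edge and deduce a local limit theorem. Their Green function estimates are our input, and we need them only at the unperturbed parameter. Several further ideas are borrowed. That the edge is a turning point of a nonlinear system is Lalley's observation for free groups \cite{Lal}, and we parametrise the solutions near it as in \cite{CR}. Obtaining response from a Poisson equation on a space of regular observables is standard, see for instance \cite{HM}. Conformal measures for the squared Martin kernel appear in \cite{G14,LL}, and Poincar\'e series on hyperbolic groups are treated by transfer operators in \cite{G14,CT}. Our contribution is the solution of the Poisson equation at the edge in a fixed H\"older class (Proposition~\ref{prop:poisson}), and the perturbation theory that this makes possible.

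The unperturbed walk has to be symmetric, although its perturbations need not be. We make no claim about walks that are far from symmetric.

\subsection{Overview of the results}

Section~\ref{sec:general} contains an abstract criterion for the analyticity of a critical value $\Lambda(b)$ attached to a family of operators $L_{b,\lambda}$. Let $U$ be the Green function at the unperturbed edge. Apart from standard facts below the edge, the criterion asks for two properties.
\begin{description}
\item[(Analyticity)] The equation for a Green function of the form $Ue^{\Psi}$ is an analytic equation between Banach spaces.
\item[(Poisson equation)] Its linearisation can be solved for all data in a hyperplane, and it has a positive null vector of linear growth.
\end{description}
In Section~\ref{sec:hyperbolic} the second property is derived from Ancona's inequalities, for groups and manifolds at once. Sections~\ref{sec:group} and~\ref{sec:manifold} give the applications, which in short form read as follows.

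\begin{thmA}
Let $\Gamma$ be a non-elementary hyperbolic group and $S$ a finite symmetric generating set. Then $\mu\mapsto\rho(\mu)$ is real-analytic on the set of symmetric probability measures with support $S$.
\end{thmA}

\begin{thmB}
Let $M$ be a closed manifold and $0<\alpha<1$. Then $g\mapsto\lambda_0(g)$ is real-analytic on a $C^{1,\alpha}$-neighbourhood of the set of smooth negatively curved metrics on $M$.
\end{thmB}

The full statements include formulas for the derivative. For groups they also allow non-symmetric perturbations with exponential tails.

\section{General method}\label{sec:general}

\subsection{The setting}

Let $X$ be a metric space with a measure $dx$ and a base point $o$, and write $|x|=d(o,x)$. The letters $c,C$ stand for positive constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

Let $\cB$ be a real Banach space of parameters, $\cB_+\subset\cB$ a set of admissible parameters, and $b_0\in\cB_+$. We are given linear operators $L_{b,\lambda}$ acting on functions on $X$, and a critical value $\Lambda(b)>0$ for each $b\in\cB_+$. Put $\lambda_*=\Lambda(b_0)$. We are also given a bounded function $\varphi\ge0$ of bounded support with $\int\varphi>0$, and a function $U>0$ with $L_{b_0,\lambda_*}U=-\varphi$. Table~\ref{tab} shows what these objects will be.

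\begin{table}[ht]
\centering
\begin{tabular}{lll}
 & Random walk & Laplacian\\[1ex]
$X$ & the group $\Gamma$ & the universal cover\\
$b$ & a weight on $\Gamma$ & a metric $g$\\
$L_{b,\lambda}$ & $\lambda P_b-1$ & $\Delta_g+\lambda$\\
$\Lambda(b)$ & $1/\rho(b)$ & $\lambda_0(g)$\\
$\varphi$ & $\delta_e$ & a smooth bump
\end{tabular}
\caption{The abstract objects in the two applications.}\label{tab}
\end{table}

We look for solutions of
\begin{equation}\label{eq:main}
L_{b,\lambda}K=-\varphi,\qquad K=Ue^{\Psi},
\end{equation}
that is, for zeros of
\[
\cF(b,\lambda,\Psi)=\frac{L_{b,\lambda}(Ue^{\Psi})+\varphi}{Ue^{\Psi}}.
\]
Derivatives of $\cF$ are always taken at $(b_0,\lambda_*,0)$. The derivative in $\Psi$ is
\[
\cL\Psi=U^{-1}L_{b_0,\lambda_*}(U\Psi).
\]

\paragraph{Assumption A.} There are Banach spaces $\cE,\cY$ of real functions on $X$, with $|\Psi(x)|\le C\|\Psi\|_{\cE}(1+|x|)$, such that the following hold. In A4 and A5, $K$ is a solution of \eqref{eq:main} with $b\in\cB_+$ and $(b,\lambda,\Psi)$ near $(b_0,\lambda_*,0)$.
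\begin{itemize}
\item[A1] $\sup_n\int_{n\le|x|<n+1}U^2<\infty$.
\item[A2] $\cF$ is real-analytic from a neighbourhood of $(b_0,\lambda_*,0)$ in $\cB\times\R\times\cE$ to $\cY$.
\item[A3] There are $N\in\cY^*$ with $N(\partial_\lambda\cF)\ne0$, a bounded operator $\cG:\ker N\to\cE$ with $\cL\cG h=-h$, and $\Phi\in\cE$ with $\cL\Phi=0$ and $\Phi(x)\ge c(1+|x|)$.
\item[A4] (a) One has $\lambda\le\Lambda(b)$. (b) There are real-analytic functions $\mathfrak g_b$ on $(0,\Lambda(b))$ with the following property. If $\lambda_1<\lambda_*$ and $b$ is close enough to $b_0$, then $\lambda_1<\Lambda(b)$, and $\int\varphi K=\mathfrak g_b(\lambda)$ whenever $\lambda\le\lambda_1$ and $K\in L^2$.
\item[A5] There is a function $U'$ with $0\le U'\le CU$ such that, if $b=b_0$ and $KU\in L^1$, then
\begin{equation}\label{eq:identity}
\int\varphi\,(U-K)=(\lambda_*-\lambda)\int KU'.
\end{equation}
\end{itemize}
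The perturbation identity \eqref{eq:identity} is a form of the resolvent identity. The substantial condition is A3.

\subsection{A family of positive solutions}

\begin{lemma}\label{lem:family}
Under Assumption A there are analytic functions $\lambda(b,t)\in\R$ and $h(b,t)\in\ker N$, defined near $(b_0,0)\in\cB\times\R$ and equal there to $\lambda_*$ and $0$, such that
\[
K_{b,t}=U\exp\big(t\Phi+\cG h(b,t)\big)
\]
solves \eqref{eq:main} with $\lambda=\lambda(b,t)$. At $(b_0,0)$ one has $\partial_t\lambda=0$, $\partial_th=0$ and
\begin{equation}\label{eq:response}
D_b\lambda\,\dot b=-\frac{N(D_b\cF\,\dot b)}{N(\partial_\lambda\cF)}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the equation $\cF(b,\lambda,t\Phi+\cG h)=0$. Its derivative in $(\lambda,h)$ is $(\dot\lambda,\dot h)\mapsto\dot\lambda\,\partial_\lambda\cF-\dot h$, which is an isomorphism from $\R\times\ker N$ onto $\cY$. The analytic implicit function theorem gives $\lambda(b,t)$ and $h(b,t)$. Their derivatives in $t$ vanish because $\cL\Phi=0$. Differentiating in $b$ and applying $N$ gives \eqref{eq:response}.
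\end{proof}

Set $\kappa(b,t)=\int\varphi K_{b,t}$. This function is analytic, and
\begin{equation}\label{eq:kappa}
\partial_t\kappa(b_0,0)=\int\varphi U\Phi>0.
\end{equation}

\begin{lemma}\label{lem:fold}
For all small $t<0$,
\[
K_{b_0,t}\le Ue^{-c|t|(1+|x|)}\qquad\text{and}\qquad\lambda(b_0,t)\le\lambda_*-ct^2.
\]
In particular $\partial_t^2\lambda(b_0,0)<0$.
\end{lemma}

\begin{proof}
The first bound follows from $\Phi\ge c(1+|x|)$ and $\|h(b_0,t)\|=O(t^2)$. With A1 it gives $K_{b_0,t}U\in L^1$ and $\int K_{b_0,t}U'\le C/|t|$. By \eqref{eq:kappa}, the left side of \eqref{eq:identity} is at least $c|t|$. The second bound follows.
\end{proof}

\subsection{Analytic response}

\begin{theorem}\label{thm:abstract}
Under Assumption A there is a real-analytic function on a neighbourhood of $b_0$ in $\cB$ which coincides with $\Lambda$ at all admissible parameters of that neighbourhood. Its derivative at $b_0$ is given by \eqref{eq:response}.
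\end{theorem}

\begin{proof}
Choose a neighbourhood $V$ of $b_0$ and an open interval $J\ni0$ such that $\lambda>0$, $\partial_t^2\lambda<0$ and $\partial_t\kappa>0$ on $V\times J$. After shrinking $V$, the implicit function theorem gives an analytic function $t(b)\in J$ with $\partial_t\lambda(b,t(b))=0$. The function
\[
\hat\Lambda(b)=\lambda(b,t(b))=\max_{t\in J}\lambda(b,t)
\]
is analytic, and its derivative at $b_0$ is \eqref{eq:response}. By A4(a), $\hat\Lambda\le\Lambda$ on $V\cap\cB_+$.

For the converse, fix $t_0<0$ in $J$ as in Lemma~\ref{lem:fold}, and fix $\lambda_1$ with $\lambda(b_0,t_0)<\lambda_1<\lambda_*$. For $(b,t)$ near $(b_0,t_0)$ we have $\lambda(b,t)<\lambda_1$. Moreover $K_{b,t}\le Ue^{-c|t_0||x|/2}$, so $K_{b,t}\in L^2$. By A4(b), for admissible $b$ near $b_0$,
\begin{equation}\label{eq:continue}
\kappa(b,t)=\mathfrak g_b(\lambda(b,t))\qquad\text{for $t$ near $t_0$}.
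\end{equation}
Suppose that $\hat\Lambda(b)<\Lambda(b)$. Then both sides of \eqref{eq:continue} are analytic on all of $J$, so they agree on $J$. Differentiating at $t(b)$ gives $\partial_t\kappa(b,t(b))=0$, a contradiction.
\end{proof}

\section{Method for hyperbolic spaces}\label{sec:hyperbolic}

We now give conditions on a Green kernel that lead to A1 and A3. In this section $X$ is one of the following:
\begin{itemize}
\item a non-elementary hyperbolic group $\Gamma$, with a word metric, counting measure and $o=e$;
\item the universal cover of a closed negatively curved manifold, with its distance and volume, $\Gamma$ being the deck group.
\end{itemize}
In both cases $X$ is Gromov hyperbolic, and $\Gamma$ acts on the left freely, isometrically and cocompactly. Fix a finite symmetric generating set $S$ of $\Gamma$, a bounded Borel fundamental domain $F\ni o$, and $D\ge1$ with $F\subset B(o,D)$. We write $|\gamma|=|\gamma o|$, and $x\sim x'$ when $d(x,x')\le1$. The Gromov product is $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$.

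\paragraph{Assumption G.} The kernel $G:X\times X\to(0,\infty)$ is Borel, symmetric and $\Gamma$-invariant. With $U=G(\cdot,o)$, it satisfies:
\begin{itemize}
\item[G1] $G$ is bounded, is bounded below on $\{d(x,y)\le r\}$ for each $r$, and tends to $0$ as $d(x,y)\to\infty$.
\item[G2] $G(x,z)\asymp G(x,y)G(y,z)$ whenever $y$ lies on a geodesic from $x$ to $z$.
\item[G3] There is $\varrho>0$ such that, for $x\sim x'$ and $y\sim y'$,
\[
\Big|\log\frac{G(x,y)G(x',y')}{G(x',y)G(x,y')}\Big|\le Ce^{-\varrho d(x,y)}.
\]
\item[G4] $\int U^{2+\eps}<\infty$ for every $\eps>0$, and $\int U^2=\infty$.
\end{itemize}

Assumption G is in force for the rest of the section. Put $\theta=\varrho/2$. We use two Banach algebras of bounded Borel functions, with norms
\begin{align*}
\|k\|_{\cH}&=\|k\|_\infty+[k],\qquad [k]=\sup_{z\sim z'}e^{\theta|z|}|k(z)-k(z')|,\\
\|h\|_{\cI}&=\|h\|_\infty+\sup_{t\in S,\,z\in X}e^{\theta|z|}|h(tz)-h(z)|.
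\end{align*}
Functions in $\cH$ are H\"older at infinity, and functions in $\cI$ are asymptotically $\Gamma$-invariant. Both spaces are stable under composition with Lipschitz functions, and under $f\mapsto f\circ\gamma$ for $\gamma\in\Gamma$. Finally, set
\[
c_x(z)=\frac{G(x,z)}{U(z)},\qquad c_\gamma=c_{\gamma o}=\frac{U\circ\gamma^{-1}}{U},\qquad p_{xy}(z)=\frac{G(x,z)G(z,y)}{G(x,y)}.
\]

\subsection{Geometric estimates}

\begin{lemma}\label{lem:geom}
\begin{itemize}
\item[(i)] For $d(x,x')\le r$ and all $y,z$,
\[
\Big|\log\frac{G(x',z)G(x,y)}{G(x,z)G(x',y)}\Big|\le C_re^{-\varrho(y|z)_x}.
\]
Similarly, $|k(y)-k(z)|\le C[k]e^{-\theta(y|z)_o}$ for $k\in\cH$.
\item[(ii)] Harnack's inequality $G(x',z)\asymp G(x,z)$ holds for $x\sim x'$. For some $\sigma>0$,
\[
ce^{-Cd(x,y)}\le G(x,y)\le Ce^{-\sigma d(x,y)}.
\]
\item[(iii)] One has $\log c_x\in\cH$ and $\|c_x\|_{\cH}\le Ce^{C|x|}$.
\item[(iv)] Let $w$ be a point of a geodesic $[x,y]$ at distance $(z|y)_x+O(1)$ from $x$. Then $d(w,z)=(x|y)_z+O(1)$ and $p_{xy}(z)\asymp G(w,z)^2$.
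\end{itemize}
\end{lemma}

\begin{proof}
By the triangle inequality, the point of a geodesic $[y,z]$ at distance $u$ from $y$ is at distance at least $(y|z)_x+|u-(x|z)_y|$ from $x$. Summing G3, or the definition of $[k]$, in unit steps along this geodesic gives (i).

Harnack's inequality is the case $y=x$ of (i), combined with G1, and it implies the lower bound in (ii). By G1 and G2 there is $\ell$ such that $G(x,z)\le\frac12G(y,z)$ whenever $y\in[x,z]$ and $d(x,y)=\ell$. This gives the upper bound.

For (iii), Harnack's inequality gives $|\log c_x|\le C(1+|x|)$. Summing G3 along $[o,x]$ gives $[\log c_x]\le Ce^{\varrho|x|}$.

In (iv), hyperbolicity places $w$ within bounded distance of all three sides of the triangle $xyz$ \cite{GH}. By Harnack's inequality, G2 applies at $w$ to each of the three factors of $p_{xy}(z)$.
\end{proof}

Harnack's inequality also lets us compare sums over the orbit $\Gamma o$ with integrals over $X$. We do this without further comment.

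\subsection{The conformal functional}

Let $\Gamma_n=\{\gamma:\ ||\gamma|-n|\le D\}$ and
\[
w_\gamma(z)=p_{oz}(\gamma o)=U(\gamma o)\,c_\gamma(z).
\]
If $|z|\ge n$, then some $\gamma o$ with $\gamma\in\Gamma_n$ lies within distance $D$ of $[o,z]$. Hence there is $c_0>0$, independent of $n$, such that
\begin{equation}\label{eq:cover}
\max_{\gamma\in\Gamma_n}w_\gamma(z)\ge2c_0\qquad\text{for }|z|\ge n.
\end{equation}
Next consider those $\gamma\in\Gamma_n$ with $(o|z)_{\gamma o}\in[l,l+1)$. For them, the point $w$ of Lemma~\ref{lem:geom}(iv) is the point of $[o,z]$ at distance $n-l+O(1)$ from $o$. They therefore contribute at most $C\int_{||u|-l|\le C}U^4$ to $\sum w_\gamma(z)^2$. By G4 there is a bounded function $\eta$, tending to $0$ at infinity, such that for all $n$ and $z$
\begin{equation}\label{eq:tail}
\sum_{\gamma\in\Gamma_n,\ (o|z)_{\gamma o}\ge l}w_\gamma(z)^2\le\eta(l).
\end{equation}

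Call a positive linear functional $m$ on $\cH$ \emph{conformal} if it vanishes on functions tending to $0$ at infinity and
\[
m\big(c_\gamma^2\cdot k\circ\gamma^{-1}\big)=m(k)\qquad\text{for all }\gamma\in\Gamma,\ k\in\cH.
\]

\begin{lemma}\label{lem:conformal}
There is a unique conformal functional $\nu$ with $\nu(1)=1$. Moreover,
\begin{equation}\label{eq:sphere}
\sum_{\gamma\in\Gamma_n}U(\gamma o)^2\le C,\qquad\int_{n\le d(w,z)<n+1}G(w,z)^2\,dz\le C,
\end{equation}
uniformly in $n$ and $w$.
\end{lemma}

\begin{proof}
Following Patterson \cite{Pat}, take a weak-$*$ limit point, as $\eps\downarrow0$, of the functionals $k\mapsto\int U^{2+\eps}k\big/\int U^{2+\eps}$. The denominator diverges by G4, so the limit vanishes on functions tending to $0$. It is conformal because
\begin{equation}\label{eq:change}
\int U^{2+\eps}\,c_\gamma^2\cdot k\circ\gamma^{-1}=\int U^2\,(U\circ\gamma)^\eps\,k
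\end{equation}
and $(U\circ\gamma/U)^\eps\to1$ uniformly.

Now let $m$ be any conformal functional with $m(1)=1$, and let $k\ge0$. Since $m(w_\gamma^2)=U(\gamma o)^2$,
\[
A_n(k):=\sum_{\gamma\in\Gamma_n}U(\gamma o)^2k(\gamma o)=m\Big(\sum_{\gamma\in\Gamma_n}k(\gamma o)w_\gamma^2\Big).
\]
For $k=1$, \eqref{eq:tail} gives the first bound in \eqref{eq:sphere}. The second follows by cocompactness.

If $\gamma\in\Gamma_n$ and $(o|z)_{\gamma o}\le n/2$, then $(\gamma o|z)_o\ge n/2-D$, and so $|k(\gamma o)-k(z)|\le C[k]e^{-\theta n/2}$. Together with \eqref{eq:tail} this shows that $\sum k(\gamma o)w_\gamma^2-k\sum w_\gamma^2\to0$ uniformly as $n\to\infty$. By \eqref{eq:cover} and \eqref{eq:tail},
\[
c\,m(k)\le\liminf_nA_n(k)\le C\,m(k).
\]
The middle term does not depend on $m$. Hence any two normalised conformal functionals satisfy $m\ge c\,m'$.

Let $\tau$ be the largest number with $m-\tau m'\ge0$. Then $m-\tau m'$ is conformal. If it were non-zero it would dominate a positive multiple of $m'$, contrary to the choice of $\tau$. So $m=\tau m'$, and $\tau=1$.
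\end{proof}

\subsection{A weighted Poincar\'e series}

For $k\in\cH$, $h\in\cI$ and $\Re\eps>0$, define
\[
Z_\eps(k,h)=\int U^{2+\eps}\,k\,h.
\]

\begin{proposition}\label{prop:series}
There are $\eps_0\in(0,1)$, $\beta>0$ and a positive functional $N$ on $\cI$ with $N(1)=1$ such that
\[
Z_\eps(k,h)-\frac{\beta\,\nu(k)N(h)}{\eps}
\]
extends holomorphically to a neighbourhood of the disc $|\eps|\le\eps_0$, and is bounded on this disc by $C\|k\|_{\cH}\|h\|_{\cI}$. In particular
\begin{equation}\label{eq:N}
N(h)=\lim_{\eps\downarrow0}\frac{\int U^{2+\eps}h}{\int U^{2+\eps}}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a transfer operator.} Let $L$ be a large integer. For $s\in\Gamma_L$ put
\[
\chi_s=(w_s-c_0)_+,\qquad\pi_s=\frac{\chi_s}{\max\big(c_0,\sum_{s'\in\Gamma_L}\chi_{s'}\big)}.
\]
These functions lie in $\cH$. By \eqref{eq:cover}, $\sum_s\pi_s(z)=1$ for $|z|\ge L$. If $\pi_s(sz)>0$, then $w_s(sz)=U(so)U(z)/U(sz)>c_0$. By Lemma~\ref{lem:geom}(ii) and (iv), this forces
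\begin{equation}\label{eq:support}
\frac{U(sz)}{U(z)}\le\frac{U(so)}{c_0}\le\frac12,\qquad|sz|\ge|z|+L-C,
\end{equation}
with $C$ independent of $L$. Define
\[
\cT_\eps k(z)=\sum_{s\in\Gamma_L}W_{s,\eps}(z)\,k(sz),\qquad W_{s,\eps}(z)=\pi_s(sz)\min\Big(\frac{U(sz)}{U(z)},\frac12\Big)^{2+\eps}.
\]
This is an entire family of bounded operators on $\cH$, and $\|\cT_\eps\|\to0$ as $\eps\to+\infty$. By \eqref{eq:support}, the minimum with $\frac12$ has no effect where $W_{s,\eps}\ne0$.

\emph{Step 2: a Fredholm property.} If $\eps_1=\eps_1(L)>0$ is small, then \eqref{eq:sphere} and \eqref{eq:support} give $\sum_s|W_{s,\eps}|\le C$ for $\Re\eps>-\eps_1$, with $C$ independent of $L$. For $z\sim z'$,
\[
\cT_\eps k(z)-\cT_\eps k(z')=\sum_sW_{s,\eps}(z)\big(k(sz)-k(sz')\big)+\sum_s\big(W_{s,\eps}(z)-W_{s,\eps}(z')\big)k(sz').
\]
Using \eqref{eq:support} in the first sum, we get
\[
[\cT_\eps k]\le Ce^{-\theta L}[k]+C_{L,\eps}\|k\|_\infty.
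\]

Let $\Pi k(z)=k(\gamma o)$ for $z\in\gamma F$; on the group $\Pi$ is the identity. Then $[\Pi k]\le C[k]$ and $|k-\Pi k|\le C[k]e^{-\theta|z|}$. Fix $L$ so large that
\[
\|\Pi\cT_\eps k\|_{\cH}\le\tfrac12\|k\|_{\cH}+C_\eps\|k\|_\infty\qquad(\Re\eps>-\eps_1).
\]
The closed subspace $\cH_0=\Pi\cH$ embeds compactly in the bounded functions. Indeed, by Lemma~\ref{lem:geom}(i), an element of its unit ball is determined up to $Ce^{-\theta n}$ by its finitely many values on $B(o,n)$. Hence $1-\Pi\cT_\eps$ has finite-dimensional kernel and closed range on $\cH_0$. It is invertible for large real $\eps$, so by stability of the index \cite{Kato} it is Fredholm on the whole half-plane $\Re\eps>-\eps_1$. By the analytic Fredholm theorem \cite{GS}, its inverse is meromorphic there.

\emph{Step 3: continuation.} Decrease $\eps_1$ so that $\int U^{2-\eps_1}e^{-\theta|z|}\,dz<\infty$. This is possible by \eqref{eq:sphere} and Lemma~\ref{lem:geom}(ii). For $\Re\eps>0$, the changes of variables $z\mapsto s^{-1}z$ give
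\[
Z_\eps(k-\cT_\eps k,h)=\int U^{2+\eps}\,k\,\Big(h-\sum_s\pi_s\cdot h\circ s^{-1}\Big).
\]
The bracket is bounded by $C\|h\|_{\cI}e^{-\theta|z|}$. So this expression is holomorphic for $\Re\eps>-\eps_1$, and the same is true of $Z_\eps(k-\Pi k,h)$. Consequently $E_\eps(k,h):=Z_\eps(k-\Pi\cT_\eps k,h)$ is a holomorphic family of bounded bilinear forms on that half-plane. The formula
\[
Z_\eps(k,h)=E_\eps\big((1-\Pi\cT_\eps)^{-1}\Pi k,\,h\big)+Z_\eps(k-\Pi k,h)
\]
continues $Z_\eps$ meromorphically, with values in bounded bilinear forms.

\emph{Step 4: the residue.} For $0<\eps\le1$, \eqref{eq:sphere} and the exponential decay of $U$ give $|Z_\eps(k,h)|\le C\|k\|_\infty\|h\|_\infty/\eps$. So the pole at $0$ is at most simple. Its residue $B(k,h)$ is non-negative for $k,h\ge0$, and $\beta:=B(1,1)>0$ by G4.

For $h\ge0$, the functional $B(\cdot,h)$ is conformal. This follows from the change of variables in \eqref{eq:change}, since $h\circ\gamma-h$ tends to $0$ at infinity. By Lemma~\ref{lem:conformal}, $B(k,h)=\nu(k)B(1,h)$. Put $N=B(1,\cdot)/\beta$, and choose $\eps_0$ so that the disc contains no other pole.
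\end{proof}

\subsection{The Poisson equation}

For $h\in\cI$ and $\Re\eps>0$, put
\[
\Psi^h_\eps(x)=\frac1{U(x)}\int G(x,z)\,U(z)^{1+\eps}h(z)\,dz=\frac{Z_\eps(c_x,h)}{U(x)}.
\]
By Proposition~\ref{prop:series} and Lemma~\ref{lem:geom}(iii), the following limits exist, uniformly on bounded sets:
\begin{equation}\label{eq:limits}
\Phi(x)=\lim_{\eps\downarrow0}\frac{\eps}{\beta}\Psi^1_\eps(x)=\frac{\nu(c_x)}{U(x)},\qquad\Psi^h(x)=\lim_{\eps\downarrow0}\Psi^h_\eps(x)\quad\text{if }N(h)=0.
\end{equation}
These functions need not be bounded, so we measure them through their increments:
\[
\|\Psi\|_*=|\Psi(o)|+\sup_{x\sim x'}|\Psi(x')-\Psi(x)|+\sup_{t\in S,\,x\sim x'}e^{\theta|x|}\big|\Psi(tx')-\Psi(tx)-\Psi(x')+\Psi(x)\big|.
\]
The exponent $\theta$ is the same as in $\cI$. This absence of loss is what allows the use of the implicit function theorem.

\begin{proposition}\label{prop:poisson}
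If $N(h)=0$, then $\|\Psi^h\|_*\le C\|h\|_{\cI}$. Moreover $\|\Phi\|_*<\infty$ and $\Phi(x)\asymp1+|x|$.
\end{proposition}

\begin{proof}
On any bounded set, $\Phi$ is bounded and $|\Psi^h|\le C\|h\|_{\cI}$. The second term of $\|\cdot\|_*$ is controlled by these bounds and the third term: write $x=\gamma x_0$ with $x_0\in F$, apply the letters of a shortest word for $\gamma$ one at a time, and sum a geometric series. It remains to estimate the third term.

\emph{Step 1: decomposition.} Fix $t\in S$ and $x\sim x'$. Let $n=|x|$ and $y=t^{-1}o$, and put
\[
q_o=p_{x'o}-p_{xo},\qquad q_y=p_{x'y}-p_{xy}.
\]
By invariance, $\Psi^h_\eps(tx)=\int p_{xy}\,G(\cdot,y)^\eps\,h\circ t$. The mixed difference of $\Psi^h_\eps$ is therefore $I_\eps+II_\eps+III_\eps$, where
\begin{align*}
I_\eps&=\int(q_y-q_o)\,U^\eps h=Z_\eps\big((q_y-q_o)/U^2,\,h\big),\\
II_\eps&=\int q_y\,(c_y^\eps-1)\,U^\eps h=Z_\eps\big((c_y^\eps-1)\,q_y/U^2,\,h\big),\\
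III_\eps&=\int q_y\,G(\cdot,y)^\eps\,(h\circ t-h).
\end{align*}
Since $p_{xy}/U^2=c_xc_y/G(x,y)$, there is a constant $A$ such that
\begin{equation}\label{eq:crude}
\|q_o/U^2\|_{\cH}+\|q_y/U^2\|_{\cH}\le Ce^{An}.
\end{equation}
Also $\|c_y^\eps-1\|_{\cH}=O(\eps)$. By Proposition~\ref{prop:series}, as $\eps\downarrow0$ with $x$ fixed, $II_\eps$ stays bounded, and it tends to $0$ if $N(h)=0$.

\emph{Step 2: pointwise bounds.} For $z\in X$ let $j=(z|o)_x\in[0,n]$ and $l=(x|o)_z$. Then $(x|z)_o=n-j$ and $|z|=n-j+l$. Writing $p=p_{xo}(z)$, we have
\[
p_{x'o}(z)=pe^{a_1},\qquad p_{xy}(z)=pe^{a_2},\qquad p_{x'y}(z)=pe^{a_1+a_2+a_3},
\]
where
\[
e^{a_1}=\frac{G(x',z)G(x,o)}{G(x,z)G(x',o)},\qquad e^{a_2}=\frac{G(z,y)G(x,o)}{G(z,o)G(x,y)},\qquad e^{a_3}=\frac{G(x',o)G(x,y)}{G(x',y)G(x,o)}.
\]
Lemma~\ref{lem:geom}(i) gives $|a_1|\le Ce^{-\varrho j}$, $|a_2|\le Ce^{-\varrho(n-j)}$ and $|a_3|\le Ce^{-\varrho n}$. Since
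\[
q_y=pe^{a_2}(e^{a_1+a_3}-1),\qquad q_y-q_o=p\big[(e^{a_1}-1)(e^{a_2}-1)+e^{a_1+a_2}(e^{a_3}-1)\big],
\]
it follows that
\begin{equation}\label{eq:q}
|q_y|\le Cp\,e^{-\varrho j},\qquad|q_y-q_o|\le Cp\,e^{-\varrho n}.
\end{equation}

Divide $X$ into cells according to the integer parts of $j$ and $l$. By Lemma~\ref{lem:geom}(iv) and \eqref{eq:sphere}, the integral of $p_{xo}$ over each cell is at most $C$. Since $\theta<\varrho$, \eqref{eq:q} yields, for $0<\eps\le1$,
\begin{equation}\label{eq:III}
|III_\eps|\le C\|h\|_{\cI}\sum_{0\le j\le n}\sum_{l\ge0}e^{-\varrho j-\theta(n-j+l)}\le C\|h\|_{\cI}\,e^{-\theta n}.
\end{equation}
For $\Re\eps=\tau\in(0,1]$ we have $|U^\eps|\le Ce^{-\sigma\tau l}$, and so
\begin{equation}\label{eq:I}
|I_\eps|\le C\|h\|_{\cI}\,\tau^{-1}(n+1)e^{-\varrho n}.
\end{equation}
Taking $h=1$, multiplying by $\eps$ and letting $\eps\downarrow0$ proves $\|\Phi\|_*<\infty$.

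\emph{Step 3: interpolation.} Let $N(h)=0$. By Proposition~\ref{prop:series} and \eqref{eq:crude}, $I_\eps$ is holomorphic on the disc $|\eps|\le\eps_0$ and is bounded there by $C\|h\|_{\cI}e^{An}$. For $0<\tau<\eps_0$, consider the domain $\{|\eps|<\eps_0,\ \Re\eps<\tau\}$. Let $\omega$ be the harmonic measure of its straight side, seen from $0$. Then $\omega\to1$ as $\tau\to0$, so we can fix $\tau$, independently of $n$ and $h$, with
\[
\varrho\omega-A(1-\omega)>\theta.
\]
Subharmonicity of $\log|I_\eps|$ and \eqref{eq:I} give
\[
|I_0|\le C\|h\|_{\cI}\big((n+1)e^{-\varrho n}\big)^{\omega}e^{An(1-\omega)}\le C\|h\|_{\cI}\,e^{-\theta n}.
\]
With \eqref{eq:III} and $II_\eps\to0$, this proves the bound on $\Psi^h$.

\emph{Step 4: growth of $\Phi$.} Let $x_i$, $0\le i\le|x|$, be the points of $[o,x]$ at integer distance $i$ from $o$. Choose $\gamma_i$ with $d(\gamma_io,x_i)\le D$. Given $z$, let $m=\lfloor(x|z)_o\rfloor$. For $i\le m$ the point $x_i$ is within bounded distance of $[o,z]$. For $i\ge m$ the point $x_m$ is within bounded distance of both $[o,z]$ and $[x_i,z]$. In either case G2 gives
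\[
c_{\gamma_i}(z)\asymp\frac{G(x_i,x_m)}{U(x_m)}.
\]
As $G$ decays exponentially,
\[
\sum_ic_{\gamma_i}(z)^2\asymp U(x_m)^{-2}\asymp\frac{c_x(z)}{U(x)},
\]
uniformly in $x$ and $z$. Apply $\nu$ and use $\nu(c_{\gamma_i}^2)=1$.
\end{proof}

\section{Random walks on hyperbolic groups}\label{sec:group}

\subsection{Mathematical setting}

Let $\Gamma$ be a non-elementary hyperbolic group, and let $\mu$ be a symmetric, finitely supported probability measure whose support generates $\Gamma$. We use the word metric of $S=\operatorname{supp}\mu\setminus\{e\}$. For a summable weight $b:\Gamma\to\R$, let
\[
P_bf(x)=\sum_\gamma b(\gamma)f(x\gamma).
\]
For $b\ge0$ put $\rho(b)=\limsup b^{*n}(e)^{1/n}$. If $b$ is also symmetric, then $\rho(b)=\|P_b\|$ is the top of the spectrum of $P_b$ on $\ell^2(\Gamma)$ \cite{Kes}. Let $R=1/\rho(\mu)$ and
\[
G_r(x,y)=\sum_{n\ge0}r^n\mu^{*n}(x^{-1}y),\qquad G=G_R.
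\]
The series converges at $r=R$ because $\Gamma$ is non-amenable, see \cite[Section~2.1]{G14}.

\subsection{Green function estimates}

We use the following results of Gou\"ezel \cite{G14}.
\begin{itemize}
\item The kernel $G$ satisfies G2 and G3 (Theorems~2.3 and~2.9).
\item $\sup_n\sum_{|x|=n}G(e,x)^2<\infty$ (Lemma~2.5).
\item $\frac{d}{dr}\big(rG_r(e,e)\big)=\sum_xG_r(e,x)^2$ tends to infinity as $r\uparrow R$ (Theorem~3.1).
\end{itemize}
Loops at $e$ that visit $x$ have length at least $2|x|$, and their total $R$-weight is at least $G(e,x)^2/G(e,e)$. Hence
\[
G(e,x)^2\le G(e,e)\sum_{n\ge2|x|}R^n\mu^{*n}(e)\longrightarrow0,
\]
which gives G1. By G1 and G2 the kernel decays exponentially, so the last two items give G4. Thus Assumption G holds.

\subsection{Analyticity of the spectral radius}

For $A>0$ let $\cB_A$ be the Banach space of weights with $\sum_\gamma|b(\gamma)|e^{A|\gamma|}<\infty$.

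\begin{theorem}\label{thm:group}
There are $A>0$ and a real-analytic function on a neighbourhood of $\mu$ in $\cB_A$ which coincides with $\rho$ on the non-negative weights of that neighbourhood. Its derivative at $\mu$ is $\dot b\mapsto\sum_\gamma\dot b(\gamma)\,\Xi(\gamma)$, where
\[
\Xi(\gamma)=\lim_{\eps\downarrow0}\frac{\sum_zG(\gamma,z)\,G(z,e)^{1+\eps}}{\sum_zG(z,e)^{2+\eps}}.
\]
In particular, $\rho$ is real-analytic on the set of symmetric probability measures with a given finite generating support.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:abstract} with $b_0=\mu$, $L_{b,\lambda}=\lambda P_b-1$, $\Lambda=1/\rho$, $\varphi=\delta_e$ and $U=G(\cdot,e)$. The admissible weights are those which are non-negative, and positive on the support of $\mu$. Let $\cY$ consist of the real functions in $\cI$, and $\cE$ of the real functions with $\|\Psi\|_*<\infty$. Condition A1 is \eqref{eq:sphere}.

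\paragraph{Proof of A2.} Write $\nabla_\gamma\Psi(x)=\Psi(x\gamma)-\Psi(x)$. Telescoping along a shortest word for $\gamma$ gives
\[
\|\nabla_\gamma\Psi\|_\infty\le|\gamma|\,\|\Psi\|_*,\qquad\|\nabla_\gamma\Psi\|_{\cI}\le Ce^{\theta|\gamma|}\|\Psi\|_*.
\]
By G3 and Harnack's inequality, $\log U\in\cE$. Also $\|e^f\|_{\cI}\le e^{\|f\|_\infty}(1+\|f\|_{\cI})$. So there is $A$ such that
\[
\big\|e^{\nabla_\gamma(\log U+\Psi)}\big\|_{\cI}\le Ce^{A|\gamma|}
\]
for all complex $\Psi$ with $\|\Psi\|_*<1$. Take $\cB=\cB_A$. Then
\[
\cF(b,\lambda,\Psi)=\lambda\sum_\gamma b(\gamma)\,e^{\nabla_\gamma(\log U+\Psi)}-1+\frac{e^{-\Psi(e)}}{U(e)}\,\delta_e
\]
is a locally bounded pointwise limit of holomorphic maps on the complexified spaces. It is therefore analytic.

\paragraph{Proof of A3.} Take $N$ from Proposition~\ref{prop:series}. We have $\partial_\lambda\cF=P_\mu U/U=R^{-1}(1-\delta_e/U(e))$, so $N(\partial_\lambda\cF)=1/R$. Since $(RP_\mu-1)G(\cdot,z)=-\delta_z$, we get $\cL\Psi^h_\eps=-U^\eps h$. Passing to the limits \eqref{eq:limits} gives $\cL\Phi=0$, and $\cL\Psi^h=-h$ when $N(h)=0$. Proposition~\ref{prop:poisson} now gives A3 with $\cG h=\Psi^h$.

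\paragraph{Proof of A4 and A5.} Let $\mathfrak g_b(\lambda)=\sum_n\lambda^nb^{*n}(e)$, whose radius of convergence is $\Lambda(b)$. A positive solution of $K=\delta_e+\lambda P_bK$ satisfies $K\ge\sum_n\lambda^nP_b^n\delta_e$. So $\mathfrak g_b(\lambda)<\infty$, which proves A4(a).

If $\lambda_1<R$ and $b$ is near $\mu$, then $\lambda_1\|P_b\|<1$, and hence $\lambda_1<\Lambda(b)$. For $\lambda\le\lambda_1$ the only solution in $\ell^2$ is the Neumann series. This proves A4(b).

Finally let $b=\mu$. Pair the equation for $K$ with $U$, pair the equation for $U$ with $K$, and subtract. By symmetry of $\mu$,
\[
U(e)-K(e)=(R-\lambda)\sum K\,P_\mu U.
\]
This is A5 with $U'=P_\mu U\le U/R$.

\paragraph{The derivative.} Formula \eqref{eq:response} gives $D\Lambda\,\dot b=-R^2N(P_{\dot b}U/U)$, so $D\rho\,\dot b=N(P_{\dot b}U/U)$. Since $U(z^{-1})=U(z)$, we have $U(z\gamma)/U(z)=c_\gamma(z^{-1})$. By \eqref{eq:N}, the functional $N$ takes the value $\nu(c_\gamma)=\Xi(\gamma)$ on this function.
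\end{proof}

Although $P_\mu$ has no eigenvector for $\rho(\mu)$ to perturb, the derivative can be read off from any sequence of approximate eigenvectors.

\begin{corollary}\label{cor:ground}
Let $f_n\in\ell^2(\Gamma)$ be real unit vectors with $\langle P_\mu f_n,f_n\rangle\to\rho(\mu)$. Then $\sum_xf_n(x\gamma)f_n(x)\to\Xi(\gamma)$ for every $\gamma\in\Gamma$.
\end{corollary}

\begin{proof}
Let $\omega(\gamma)$ be a pointwise limit of these sums along a subsequence. For $\tau>0$,
\[
\rho\big(\mu+\tau(\delta_\gamma+\delta_{\gamma^{-1}})\big)\ge\rho(\mu)+2\tau\,\omega(\gamma).
\]
We have $\Xi(\gamma^{-1})=\Xi(\gamma)$, because $\rho$ is unchanged when a weight is composed with inversion. Letting $\tau\downarrow0$ therefore gives $\omega\le\Xi$. Since $\|(P_\mu-\rho(\mu))f_n\|\to0$, we have $P_\mu\omega=\rho(\mu)\omega$, and $\Xi=U\Phi$ satisfies the same equation. So $\Xi-\omega$ is a non-negative eigenfunction which vanishes at $e$. It vanishes identically, because the support of $\mu$ generates $\Gamma$.
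\end{proof}

\section{The Laplacian on the universal cover}\label{sec:manifold}

\subsection{Mathematical setting}

Let $M$ be a closed connected manifold, $g_0$ a smooth metric of negative sectional curvature, and $X$ the universal cover. Distances, volumes, covariant derivatives and $\Delta=\operatorname{div}\nabla$ refer to $g_0$ unless another metric is indicated. For a metric $g$ on $M$, lifted to $X$,
\[
\lambda_0(g)=\inf_{f\in C_c^\infty(X),\ f\ne0}\frac{\int|df|_g^2\,d\mathrm{vol}_g}{\int f^2\,d\mathrm{vol}_g}.
\]
Put $\lambda_*=\lambda_0(g_0)>0$. With $\wp_t$ the heat kernel, let
\[
\bG_\lambda(x,y)=\int_0^\infty e^{\lambda t}\wp_t(x,y)\,dt,\qquad\bG=\bG_{\lambda_*}.
\]

\subsection{Green function estimates}

We use the following results from Ledrappier and Lim \cite{LL}.
\begin{itemize}
\item The kernel $\bG$ is finite off the diagonal and locally integrable (Lemma~2.1), and it decays exponentially (Theorem~1.3).
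\item The estimates G2 and G3 hold for $\bG$ when $x,y,z$, respectively $x,y$, are sufficiently far apart (Section~3). These are the Ancona--Gou\"ezel inequality and the estimate behind the H\"older continuity of the Martin kernel.
\item The integrals of $\bG(x,\cdot)^2$ over spheres of radius at least $1$ about $x$ are uniformly bounded (Section~2, after Hamenst\"adt).
\item For $x\ne y$, the derivative $\partial_\lambda\bG_\lambda(x,y)=\int\bG_\lambda(x,z)\bG_\lambda(z,y)\,dz$ is asymptotic to a positive multiple of $(\lambda_*-\lambda)^{-1/2}$ as $\lambda\uparrow\lambda_*$.
\end{itemize}

We first remove the singularity on the diagonal. Let $r_0<1$ be smaller than the injectivity radius of $M$, and let $u>0$ solve $(\Delta+\lambda_*)u=0$ near the closed ball $B(o,r_0)$. The function $v=\bG(\cdot,o)/u$ tends to infinity at $o$. Choose $T$ larger than its supremum on $\{r_0/2\le|x|\le r_0\}$. Let $\psi$ be smooth, concave and non-decreasing, equal to the identity on $(0,T]$ and constant on $[2T,\infty)$. Define $U=u\,\psi(v)$ on $B(o,r_0)$ and $U=\bG(\cdot,o)$ elsewhere. Then $U$ is smooth and positive, and
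\[
(\Delta+\lambda_*)U=-\varphi,\qquad\varphi=-u\,\psi''(v)\,|\nabla v|^2\ge0,
\]
where $\varphi$ is smooth, compactly supported and not identically zero.

Now set $G(x,y)=\bG(x,y)$ for $d(x,y)\ge r_0$, set $G(x,\gamma o)=G(\gamma o,x)=U(\gamma^{-1}x)$, and set $G=1$ on all remaining pairs. The quoted results and Harnack's inequality show that $G$ satisfies Assumption G, with $G(\cdot,o)=U$.

Fix $\alpha\in(0,1)$. For a tensor field $f$ on $X$, let $|f|_{k,x}$ be its $C^{k,\alpha}$ norm on $B(x,1)$. Let $\cI^k$ be the space of tensor fields of a given type with finite norm
\[
\sup_x|f|_{k,x}+\sup_{t\in S,\,x\in X}e^{\theta|x|}\,|t^*f-f|_{k,x}.
\]
These spaces are stable under tensor products and contractions. They contain the $C^{k,\alpha}$ fields which are $\Gamma$-invariant or compactly supported. Let $\cY\subset\cI$ be the space of real functions in $\cI^0$, and let
\[
\cE=\{\Psi:\ d\Psi\in\cI^1\},\qquad\|\Psi\|_{\cE}=|\Psi(o)|+\|d\Psi\|_{\cI^1}.
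\]
In the present setting
\[
\cL\Psi=\Delta\Psi+2\langle d\log U,d\Psi\rangle-\frac{\varphi}{U}\,\Psi.
\]

\begin{lemma}\label{lem:schauder}
One has $\log U\in\cE$. If $\Psi$ is continuous, $\|\Psi\|_*<\infty$, and $\cL\Psi=-h$ in the sense of distributions with $h\in\cY$, then
\[
\|\Psi\|_{\cE}\le C\big(\|\Psi\|_*+\|h\|_{\cY}\big).
\]
\end{lemma}

\begin{proof}
We use interior Schauder estimates \cite{GT} on balls of radius $2$. Their constants are uniform by cocompactness. Together with Harnack's inequality, they bound $d\log U$ and all its derivatives.

Let $t\in S$ and $v_t=t^*U/U$. This function is bounded above and below, and outside a compact set it solves $\Delta v_t+2\langle d\log U,dv_t\rangle=0$. By G3 its oscillation on $B(x,2)$ is $O(e^{-\varrho|x|})$. Hence $|d\log v_t|_{1,x}\le Ce^{-\varrho|x|}$, and so $\log U\in\cE$.

Put $m=\|\Psi\|_*+\|h\|_{\cY}$. The Schauder estimate for $\Psi-\Psi(x)$ gives $|d\Psi|_{1,x}\le Cm$, since the term of order zero has compact support. Outside a compact set, $Q=t^*\Psi-\Psi$ solves
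\[
\Delta Q+2\langle d\log U,dQ\rangle=-(t^*h-h)-2\langle d\log v_t,\,d(t^*\Psi)\rangle.
\]
On $B(x,2)$, both the $C^\alpha$ norm of the right side and the oscillation of $Q$ are at most $Cme^{-\theta|x|}$. The Schauder estimate for $Q-Q(x)$ gives $|dQ|_{1,x}\le Cme^{-\theta|x|}$.
\end{proof}

\subsection{Analyticity of the bottom of the spectrum}

\begin{theorem}\label{thm:manifold}
The function $g\mapsto\lambda_0(g)$ is real-analytic on a neighbourhood of $g_0$ in the space of $C^{1,\alpha}$ metrics on $M$. If $\dot\Delta$ denotes the derivative of $\Delta_g$ at $g_0$ in the direction $\dot g$, then
\[
D\lambda_0(g_0)\,\dot g=-\lim_{\eps\downarrow0}\frac{\int_XU^{1+\eps}\,\dot\Delta U}{\int_XU^{2+\eps}}.
\]
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:abstract} with $L_{g,\lambda}=\Delta_g+\lambda$ and $\Lambda=\lambda_0$. Here $\cB$ is the space of symmetric $2$-tensors of class $C^{1,\alpha}$ on $M$, and $\cB_+$ is the open set of metrics. Condition A1 is \eqref{eq:sphere}.

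\paragraph{Proof of A2.} With $w=\log U+\Psi$,
\[
\cF(g,\lambda,\Psi)=g^{ij}\nabla_i\nabla_jw+Y^i\nabla_iw+g^{ij}\nabla_iw\,\nabla_jw+\lambda+\varphi e^{-w},
\]
where the $\Gamma$-invariant vector field $Y$ is polynomial in $g^{-1}$ and $\nabla g$. By Lemma~\ref{lem:schauder}, $w\in\cE$. Each term is therefore an analytic map into $\cY$.

\paragraph{Proof of A3.} Here $\partial_\lambda\cF=1$, so $N(\partial_\lambda\cF)=1$. For $h\in\cY$ and $\eps\ge0$, let
\[
\Theta^h_\eps(x)=\frac1{U(x)}\int_{B(x,r_0)}(\bG-G)(x,z)\,U(z)^{1+\eps}h(z)\,dz.
\]
For $\eps>0$ the function $U\cdot(\Psi^h_\eps+\Theta^h_\eps)$ is the $\bG$-potential of $U^{1+\eps}h$. It is continuous, and
\[
\cL(\Psi^h_\eps+\Theta^h_\eps)=-U^\eps h
\]
in the sense of distributions. As $\eps\downarrow0$, $\Theta^h_\eps\to\Theta^h_0$ locally uniformly. By \eqref{eq:limits}, $\Phi$ is continuous and $\cL\Phi=0$. Likewise, if $N(h)=0$, then $\cG h:=\Psi^h+\Theta^h_0$ is continuous and $\cL\cG h=-h$.

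The kernel $\bG-G$ is $\Gamma$-invariant, and its integrals in absolute value over $B(x,r_0)$ are bounded. For $z\sim x$ and $t\in S$, G3 gives
\[
\Big|\frac{U(tz)}{U(tx)}-\frac{U(z)}{U(x)}\Big|\le Ce^{-\varrho|x|}.
\]
Hence $\|\Theta^h_0\|_*\le C\|\Theta^h_0\|_{\cI}\le C\|h\|_{\cI}$. Proposition~\ref{prop:poisson} and Lemma~\ref{lem:schauder} now give A3.

\paragraph{Proof of A4 and A5.} If $K>0$ and $(\Delta_g+\lambda)K\le0$, then for every $f\in C_c^\infty(X)$
\[
\int|df|_g^2\,d\mathrm{vol}_g\ge\int f^2\,\frac{-\Delta_gK}{K}\,d\mathrm{vol}_g\ge\lambda\int f^2\,d\mathrm{vol}_g.
\]
This is A4(a). The function $\lambda_0$ is continuous under uniform convergence of metrics, so $\lambda_1<\lambda_0(g)$ for $g$ near $g_0$. Since $|dK|\le CK$, a solution $K\in L^2$ lies in $H^1(X)$. For $\lambda\le\lambda_1$ it therefore equals $(-\Delta_g-\lambda)^{-1}\varphi$. This gives A4(b) with
\[
\mathfrak g_g(\lambda)=\int\varphi\,(-\Delta_g-\lambda)^{-1}\varphi\,dx.
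\]

Finally, let $g=g_0$ and $KU\in L^1$. The vector field $K\nabla U-U\nabla K$ is integrable, and so is its divergence $\varphi(U-K)-(\lambda_*-\lambda)KU$. Since $X$ is complete, the divergence integrates to zero. This is A5 with $U'=U$.

The formula for the derivative follows from \eqref{eq:response} and \eqref{eq:N}, because $D_g\cF\,\dot g=\dot\Delta U/U$.
\end{proof}

Ledrappier and Shu \cite{LS} showed that locally symmetric metrics are critical points of the drift and of the entropy. The same holds for the third invariant.

\begin{corollary}
Let $g_\tau$ be a smooth curve of smooth metrics of constant volume, with $g_0$ negatively curved and locally symmetric. Then $\frac{d}{d\tau}\lambda_0(g_\tau)=0$ at $\tau=0$.
\end{corollary}

\begin{proof}
Let $h_{\mathrm{vol}}$ denote the volume entropy. By \cite{Bro}, $h_{\mathrm{vol}}(g_\tau)^2/4-\lambda_0(g_\tau)\ge0$, and equality holds at $\tau=0$. Both terms are differentiable, by \cite{KKPW} and Theorem~\ref{thm:manifold}, so their derivatives at $0$ agree. At constant volume $h_{\mathrm{vol}}$ is minimal at $g_0$ \cite{Katok,BCG}, so this derivative is zero.
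\end{proof}

\end{document}
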